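\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Recursive bias estimation and the exact minimax risk\\ of regression in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax risk of fully nonparametric regression, including its constant, when the number $d$ of covariates grows with the sample size $n$. The covariates are independent and identically distributed, and $n$ may lie anywhere in the range $\log d\ll\log n\ll d^2$. Over the H\"older ball of integer order $\nu$ and radius $L$, the risk is equivalent to $L^2\{d\,T(d^{-1}\log n)\}^{-\nu}$. Here $T(\alpha)$ is the smallest Dirichlet energy of a univariate correlation kernel whose von Neumann entropy is at least $\alpha$. Iterative bias reduction of a product kernel smoother, stopped by generalized cross-validation, attains this risk for all $\nu$ and $L$ at once. For Gaussian covariates $T$ is explicit, and the Gaussian kernel is an optimal pilot at exponential sample sizes. At those sample sizes no local averaging smoother is even uniformly consistent.
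\end{abstract}

\noindent\textbf{AMS classification:} 62G08, 62C20.\\
\textbf{Keywords:} nonparametric regression, curse of dimensionality, exact constant, kernel, $L_2$-boosting, stopping rules.

\section{Introduction}

Nonparametric regression seeks to recover $m(x)=\E[Y\mid X=x]$, $x\in\R^d$, from $n$ observed pairs under no assumption other than smoothness. When $m$ has $\nu$ bounded derivatives, the best mean squared error decreases like $n^{-2\nu/(2\nu+d)}$ \cite{Stone}. This rate is the usual measure of the \textit{curse of dimensionality}, but it says little when the dimension is in fact large. If $\log n$ is at most of order $d$, the rate does not tend to zero. Everything then depends on the constant in front of it, and two rate optimal smoothers can behave very differently.

Cornillon, Hengartner and Matzner-L\o ber \cite{CHM} reported such a difference. They start from a pilot that oversmooths, correct it many times by smoothing its residuals, and stop by generalized cross-validation (GCV). The scheme extends Tukey's twicing \cite{Tukey} and is a form of $L_2$-boosting \cite{BY}. In their experiments it improves on a tuned base smoother, and its kernel version performs well with $d=13$ and $n=506$. Their rate results concern thin plate splines with $d$ fixed and $\nu>d/2$. Two questions are left. How well can a smooth function of many variables be estimated? Does iterative bias reduction reach that limit?

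We answer both questions for independent covariates with a common law $\mu$. The minimax risk over the H\"older ball is
\[
(1+o(1))\,L^2\Big\{d\,T\Big(\frac{\log n}{d}\Big)\Big\}^{-\nu},
\]
where $T$ solves a one-dimensional variational problem that involves only $\mu$. A bias corrected kernel smoother attains this value without knowing $\nu$, $L$ or the noise level. For example, with $n=4^d$ standard Gaussian design points, the risk is equivalent to $L^2(2d)^{-\nu}$.

The classical exact constants for integrated squared error are those of Pinsker \cite{Pinsker} and Nussbaum \cite{Nussbaum}, and they rely on the class being an ellipsoid. Lu, Ding, Zhang and Lin \cite{Lu} extend them to ellipsoids defined by inner product kernels on the sphere, with $n$ polynomial in $d$. For H\"older balls, exact constants are known in the uniform norm \cite{Korostelev} and, for $\nu\le2$ and $d\to\infty$, at a point \cite{Young}. Two works are closest to our setting. K\"uhn, Mayer and Ullrich \cite{KMU} find the widths of periodic Sobolev ellipsoids for all $n$ and $d$, up to constant factors. Bizeul and Klartag \cite{BK} show that the minimax risk of Lipschitz regression is of order $\log d/\log n$ for Gaussian and certain other log-concave designs; for product designs they cover $d^5\le n\le e^{c\sqrt d\log d}$. We obtain the constant, for every integer $\nu$ and up to sample sizes far beyond $e^d$. In general it is not the constant suggested by counting eigenvalues (see Section 5).

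Section 2 describes the procedure and gives a risk bound that is free of the dimension. Section 3 defines $T$ and states the minimax theorem. Section 4 shows that iterative bias reduction attains the minimax risk and that local averaging does not. Section 5 treats Gaussian covariates. All proofs are in the Appendix.

\section{Iterative bias reduction}

\subsection{Preliminaries}

We observe
\begin{equation}
Y_i=m(X_i)+\varepsilon_i,\qquad i=1,\dots,n,
\end{equation}
where the $X_i$ are independent with law $\mu^{\otimes d}$. The errors are independent $\mathcal N(0,\sigma^2)$ variables, independent of the covariates, with $\sigma>0$. The upper bounds use only their mean and variance. We assume that the density $p$ of $\mu$ satisfies one of the following conditions:
\begin{itemize}
\item[(C)] $p$ is continuous and positive on $[0,1]$ and vanishes elsewhere;
\item[(G)] $p$ is the standard Gaussian density.
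\end{itemize}
Write $\|\cdot\|$ for the norm of $L_2(\mu^{\otimes d})$, and let $|\nabla^jm|^2=\sum_{i_1,\dots,i_j}(\partial_{i_1}\cdots\partial_{i_j}m)^2$, the integrand of the thin plate penalty. For an integer $\nu\ge1$, consider the following classes of functions on the support of the design:
\begin{align*}
\mathcal C^\nu(L)&=\{m:\ \sup_x|\nabla^jm(x)|\le L,\ \ 0\le j\le\nu\},\\
\mathcal W^\nu(L)&=\{m:\ \sup_x|m(x)|\le L,\ \ \|\nabla^jm\|\le L,\ \ 1\le j\le\nu\}.
\end{align*}
The first is a H\"older ball, and it is contained in the second, a ball of bounded Sobolev functions. We keep $\mu,\nu,L,\sigma$ fixed, put $\alpha_n=d^{-1}\log n$, and take limits along sequences with
\begin{equation}\label{range}
d\to\infty,\qquad \frac{\log n}{\log d}\to\infty,\qquad \frac{\log n}{d^2}\to0 .
\end{equation}

\subsection{Bias reduction of product kernel smoothers}

A \textit{pilot} is a kernel $K_1(x,y)=\sum_iv_i(x)v_i(y)$ on $\R$, with measurable $v_i$, such that $\int K_1(x,x)\,d\mu(x)\le1$. Let $K(x,y)=\prod_{j=1}^dK_1(x_j,y_j)$, and denote by $\|\cdot\|_K$ the norm of its reproducing kernel Hilbert space. The smoothing matrix $S$ and the weight vector $S(x)$ are
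\[
S_{il}=\frac{K(X_i,X_l)}{\bar n},\qquad S(x)_l=\frac{K(x,X_l)}{\bar n},\qquad \bar n=\max\Big\{n,\sum_iK(X_i,X_i)\Big\}.
\]
We divide by a constant, whereas \cite{CHM} divide by row sums. The matrix $S$ is then positive semidefinite with trace at most one, so the pilot oversmooths heavily. After $k-1$ bias corrections the fit is
\[
\hat m_k(x)=S(x)'\hat\beta_k,\qquad \hat\beta_k=\sum_{j=0}^{k-1}(I-S)^jY .
\]
Its values at the design points are $S_kY$, where $S_k=I-(I-S)^k$.

\subsection{Data-driven choice of the number of steps}

Let $k_n=\lfloor ne^{-\sqrt{\log n}}\rfloor$, and let $\hat k$ minimize the GCV criterion
\[
\frac{n^{-1}|Y-S_kY|^2}{(1-n^{-1}\tr S_k)^2},\qquad 1\le k\le k_n .
\]
Our estimator $\tilde m$ is $\hat m_{\hat k}$ truncated to $[-\log n,\log n]$. The next bound is in the spirit of known results on early stopping \cite{YRC,RWY}.

\begin{proposition}\label{gcv}
There is an absolute constant $C$ such that, for $n\ge C$, every $d$, every pilot and every $m$ with $|m|\le\log n$,
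\[
\E\|\tilde m-m\|^2\le\big(1+3e^{-\sqrt{\log n}}\big)\inf_u\Big\{\|m-u\|^2+\frac{\|u\|_K^2}{k_n}\Big\}+C(1+\sigma^2)(\log n)^4e^{-\sqrt{\log n}/4}.
\]
\end{proposition}

\section{The exact minimax risk}

\subsection{Energy and entropy of a kernel}

A \textit{feature map} is a locally absolutely continuous map $\varphi$ from the support of $\mu$ to the unit sphere of $\ell_2$. It defines the correlation kernel $\langle\varphi(x),\varphi(y)\rangle$. The eigenvalues $\lambda_0\ge\lambda_1\ge\cdots$ of this kernel on $L_2(\mu)$ are nonnegative and sum to one. Define
\[
\En(\varphi)=\int|\varphi'|^2d\mu,\qquad \Ent(\varphi)=-\sum_i\lambda_i\log\lambda_i,
\]
and
\begin{equation}\label{defT}
T(\alpha)=\inf\{\En(\varphi):\ \Ent(\varphi)\ge\alpha\}.
\end{equation}
The entropy of a kernel is studied by Bach \cite{Bach}. Problem (\ref{defT}) is known in quantum statistical physics, where it appears as the minimization of free energy at a prescribed density \cite{Mermin,MP}.

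Let $h=-\int p\log p$ be the differential entropy of $\mu$, and let $\ell_1=\inf_u\int u'^2d\mu/\operatorname{var}_\mu(u)$ be its spectral gap.

\begin{proposition}\label{propT}
The function $T$ is convex, vanishes at zero, and is finite and positive on $(0,\infty)$. Moreover,
\[
T(\alpha)\sim\frac{\ell_1\,\alpha}{\log(1/\alpha)}\quad(\alpha\to0),\qquad\quad T(\alpha)\sim2\pi e^{2\alpha-2h-1}\quad(\alpha\to\infty).
\]
\end{proposition}

\subsection{Main result}

\begin{theorem}\label{main}
Assume (C) or (G), and let $\mathcal C^\nu(L)\subset\mathcal F\subset\mathcal W^\nu(L)$. Under (\ref{range}),
\begin{equation}\label{formula}
\inf_{\hat m}\sup_{m\in\mathcal F}\E\|\hat m-m\|^2=(1+o(1))\,\frac{L^2}{\{d\,T(\alpha_n)\}^{\nu}},
\end{equation}
where the infimum is over all estimators.
\end{theorem}

The formula can be understood as follows. The Gaussian field with covariance $\prod_j\langle\varphi(x_j),\varphi(y_j)\rangle$ has about $e^{d\Ent(\varphi)}$ effective components \cite{LT}, so it cannot be learned if $\Ent(\varphi)>\alpha_n$. The norm of its $\nu$th derivative concentrates at $\{d\En(\varphi)\}^{\nu/2}$. We show that the field can be modified on a small set so that this bound holds everywhere, with no loss in the constant. For the upper bound, the Lagrange multiplier of the constraint $|\varphi|=1$ provides a pilot.

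\medskip
\noindent\textbf{Remark 1:} By Proposition \ref{propT}, the minimax risk is equivalent to
\[
L^2\Big(\frac{\log(d/\log n)}{\ell_1\log n}\Big)^{\nu}\quad\text{if }\log n\ll d,\qquad\quad
L^2\Big(\frac{e^{2h+1}}{2\pi d}\Big)^{\nu}n^{-2\nu/d}\quad\text{if }\log n\gg d .
\]
For uniform covariates, $\ell_1=\pi^2$ and $h=0$. With $\nu=1$, the first expression gives the exact constant in the rate of \cite{BK}, for bounded functions and superpolynomial $n$.

\medskip
\noindent\textbf{Remark 2:} The noise level does not appear in (\ref{formula}). An upper limit on $n$ is therefore needed. The one in (\ref{range}) is the condition under which $n^{-2\nu/d}$ is equivalent to Stone's rate.

\section{Iterative bias reduction of kernel smoothers}

\subsection{Adaptation to the smoothness and to the design}

Since $T$ does not depend on $\nu$, one can hope for a single pilot that is optimal at all orders of smoothness.

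\begin{theorem}\label{adapt}
Assume (C) or (G). There are pilots depending only on $(\mu,n,d)$ such that, under (\ref{range}), for all $\nu$, $L$ and $\sigma$,
\begin{equation}\label{attain}
\sup_{m\in\mathcal W^\nu(L)}\E\|\tilde m-m\|^2=(1+o(1))\,\frac{L^2}{\{d\,T(\alpha_n)\}^{\nu}} .
\end{equation}
\end{theorem}

The pilot can also be selected from the data. Put $x\wedge y=\min(x_+,y_+)$, and fix an enumeration of the kernels
\[
e^{-t(x-y)^2/2}\qquad\text{and}\qquad t(1+x\wedge y)+\sum_{i=1}^rP_i(x)P_i(y),
\]
where $t>0$ is rational and the $P_i$ are polynomials with rational coefficients. Keep the first $\lceil\log n\rceil$ of them. If $\alpha_n<1/e$, set $s=\alpha_n/\log(1/\alpha_n)$ and add the two kernels
\begin{equation}\label{skernels}
1-s+s(x\wedge y)\qquad\text{and}\qquad(1-s)\sum_{i\ge0}s^i\,\mathrm{He}_i(x)\mathrm{He}_i(y),
\end{equation}
where the $\mathrm{He}_i$ are the orthonormal Hermite polynomials. Compute $\tilde m$ for each candidate on half of the sample, and keep the fit with the smallest squared error on the other half.

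\begin{theorem}\label{universal}
Assume (\ref{range}) and $\log n=O(d)$. The estimator selected by data splitting satisfies (\ref{attain}) for all $\nu$, $L$, $\sigma$ and all designs satisfying (C) or (G).
\end{theorem}

\subsection{Smoothers without bias correction}

A \textit{local averaging} smoother has the form $\sum_iw_i(x)Y_i$, where the weights are nonnegative, sum to one and do not depend on the responses. Nearest neighbor smoothers are of this type. So are Nadaraya--Watson smoothers with any nonnegative kernel and any bandwidths.

\begin{proposition}\label{local}
Assume (C) or (G), $d\to\infty$ and $\log n=O(d)$. There is $c>0$ such that, for large $d$, every local averaging smoother satisfies $\sup_{m\in\mathcal C^\nu(L)}\E\|\hat m-m\|^2\ge cL^2$.
\end{proposition}

When $\log n$ is proportional to $d$, such smoothers therefore miss the minimax risk by a factor of order at least $d^\nu$.

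\section{An example: Gaussian covariates}

\begin{theorem}\label{gauss}
Assume (G). For $\alpha>0$, define $\kappa>0$ by $(1+\kappa)\log(1+\kappa)-\kappa\log\kappa=\alpha$. Then
\[
T(\alpha)=\kappa(1+\kappa).
\]
If $d\to\infty$ and $\alpha_n\to\alpha$, the Gaussian pilot $K_1(x,y)=\exp\{-T(\alpha)(x-y)^2/2\}$ satisfies (\ref{attain}) for all $\nu$, $L$ and $\sigma$.
\end{theorem}

The sample sizes $n=4^d$ and $n=(27/4)^d$ correspond to $\kappa=1$ and $\kappa=2$. The minimax risks are then equivalent to $L^2(2d)^{-\nu}$ and $L^2(6d)^{-\nu}$.

There are $e^{(\alpha+o(1))d}$ Hermite polynomials of degree at most $\kappa d$. Counting eigenvalues, as one does for an ellipsoid, would thus suggest the value $L^2(\kappa d)^{-\nu}$. The minimax risk is smaller by the factor $(1+\kappa)^\nu$. The reason is that polynomials of this degree carry their mass where the design is exponentially sparse, and a bounded function has negligible mass there.

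\section{Conclusion}

For independent and identically distributed covariates, one function $T$ describes the curse of dimensionality at all integer orders of smoothness. Iterative bias reduction of a suitable product kernel attains the resulting bound, so no other method improves on its worst case risk to first order.

The results are asymptotic in $d$, and we have not assessed their accuracy in moderate dimensions. The list of candidates in Theorem \ref{universal} is meant for the proof rather than for practice. We have not treated dependent covariates, fractional smoothness or pilots normalized by row sums.

\begin{thebibliography}{99}\small
\bibitem{Bach} F. Bach. Information theory with kernel methods. \textit{IEEE Trans. Inform. Theory} 69, 2023.
\bibitem{BK} P. Bizeul and B. Klartag. Entropy and learning of Lipschitz functions under log-concave measures. arXiv:2509.10355, 2025.
\bibitem{BY} P. B\"uhlmann and B. Yu. Boosting with the $L_2$ loss: regression and classification. \textit{J. Amer. Statist. Assoc.} 98, 2003.
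\bibitem{CHM} P.-A. Cornillon, N. Hengartner and E. Matzner-L\o ber. Recursive bias estimation for multivariate regression smoothers. arXiv preprint, May 2011.
\bibitem{Korostelev} A. P. Korostelev. An asymptotically minimax regression estimator in the uniform norm up to exact constant. \textit{Theory Probab. Appl.} 38, 1993.
\bibitem{KMU} T. K\"uhn, S. Mayer and T. Ullrich. Counting via entropy: new preasymptotics for the approximation numbers of Sobolev embeddings. arXiv:1505.00631, 2015.
\bibitem{Lieb} E. H. Lieb. Density functionals for Coulomb systems. \textit{Int. J. Quantum Chem.} 24, 1983.
\bibitem{LT} M. A. Lifshits and E. V. Tulyakova. Curse of dimensionality in approximation of random fields. \textit{Probab. Math. Statist.} 26, 2006.
\bibitem{Lu} W. Lu, J. Ding, H. Zhang and Q. Lin. On the Pinsker bound of inner product kernel regression in large dimensions. arXiv:2409.00915, 2024.
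\bibitem{MP} F. M\'ehats and O. Pinaud. An inverse problem in quantum statistical physics. arXiv:1002.1453, 2010.
\bibitem{Mermin} N. D. Mermin. Thermal properties of the inhomogeneous electron gas. \textit{Phys. Rev.} 137, 1965.
\bibitem{Nussbaum} M. Nussbaum. Spline smoothing in regression models and asymptotic efficiency in $L_2$. \textit{Ann. Statist.} 13, 1985.
\bibitem{Pinsker} M. S. Pinsker. Optimal filtering of square-integrable signals in Gaussian noise. \textit{Probl. Inf. Transm.} 16, 1980.
\bibitem{RWY} G. Raskutti, M. J. Wainwright and B. Yu. Early stopping and non-parametric regression: an optimal data-dependent stopping rule. \textit{J. Mach. Learn. Res.} 15, 2014.
\bibitem{Stone} C. J. Stone. Optimal global rates of convergence for nonparametric regression. \textit{Ann. Statist.} 10, 1982.
\bibitem{Tukey} J. W. Tukey. \textit{Exploratory Data Analysis}. Addison-Wesley, 1977.
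\bibitem{YRC} Y. Yao, L. Rosasco and A. Caponnetto. On early stopping in gradient descent learning. \textit{Constr. Approx.} 26, 2007.
\bibitem{Young} E. H. Young. The augmented van Trees inequality. arXiv:2603.04686, 2026.
\end{thebibliography}

\section*{Appendix}

Constants $C,c>0$ do not depend on $n$ or $d$. Let $N$ be the self-adjoint operator on $L_2(\mu)$ with quadratic form $\int u'^2d\mu$, and let $0=\ell_0<\ell_1\le\cdots$ be its eigenvalues. Under (C), the form domain is the Sobolev space $\mathbb H^1$ on $[0,1]$, and $\ell_i\asymp i^2$ by comparison with the uniform law. Under (G), $N\mathrm{He}_i=i\,\mathrm{He}_i$. For an operator $A$ on $L_2(\mu)$, the bold letter $\bA$ denotes the sum of the $d$ copies of $A$ acting on the separate coordinates.

A \textit{state} is a positive operator $\rho=\sum_i\lambda_i\,u_i\otimes u_i$ of trace one on $L_2(\mu)$. Its density is $q_\rho=\sum_i\lambda_iu_i^2$, its energy is $\En(\rho)=\tr\rho N$, and its entropy is $\Ent(\rho)=-\sum_i\lambda_i\log\lambda_i$. The kernel of a feature map is a state with density one and with the same energy and entropy as the map. We use the concavity of $\Ent$ and the Gibbs inequality
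\begin{equation}\label{gibbs}
\Ent(\rho)\le\tr\rho H+\log\tr e^{-H},
\end{equation}
which is an equality when $\rho$ is proportional to $e^{-H}$.

\subsection*{Proof of Proposition \ref{gcv}}

Put $\eta=e^{-\sqrt{\log n}}$ and write $\|\cdot\|_n$ for the empirical norm. For $s\in[0,1]$ we have $(1-s)^{2k}\le(1+2ks)^{-1}$. Hence
\[
|Y-S_kY|^2\le Y'(I+2kS)^{-1}Y=\min_u\Big\{n\|Y-u\|_n^2+\frac{\bar n}{2k}\|u\|_K^2\Big\}.
\]
Also $\E\bar n\le2n$, and $\tr S_k\le k\le\eta n$ for $k\le k_n$. Comparing the GCV criterion at $\hat k$ and at $k_n$ gives, for every fixed $u$,
\[
\E\|Y-\hat m_{\hat k}\|_n^2\le(1-\eta)^{-2}\big\{\sigma^2+\|m-u\|^2+\|u\|_K^2/k_n\big\}.
\]
Since $s\{\sum_{j<k}(1-s)^j\}^2\le k$, we have $\hat\beta_k'S\hat\beta_k\le k|Y|^2$. Therefore, for all $k\le k_n$,
\[
\|\hat m_k\|_K^2\le k_n\|Y\|_n^2,\qquad |\varepsilon'S_kY|\le(\varepsilon'S\varepsilon)^{1/2}k_n^{1/2}|Y| .
\]
Use $\E\varepsilon'S\varepsilon\le\sigma^2$ and the identity $\|\hat m-m\|_n^2=\|Y-\hat m\|_n^2-\|\varepsilon\|_n^2+2\langle\varepsilon,\hat m-m\rangle_n$. These give the stated bound for $\E\|\hat m_{\hat k}-m\|_n^2$, and truncation can only decrease this loss.

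It remains to pass to the population norm. Outside an event of probability $(\sigma^2+\log^2n)\eta^{1/2}$ we have $\|Y\|_n^2\le\eta^{-1/2}$, and so $\|\hat m_{\hat k}\|_K^2\le n\eta^{1/2}$. Because $\E K(X,X)\le1$, this ball has Rademacher complexity at most $\eta^{1/4}$. The truncated squared loss is bounded by $4\log^2n$ and is $4\log n$-Lipschitz. By symmetrization and contraction, the expected supremum over the ball of the difference between population and empirical losses is at most $C\eta^{1/4}\log^2n$. The exceptional event contributes at most $4\log^2n$ times its probability. \qed

\subsection*{Proof of Proposition \ref{propT}}

The map $\sqrt a\,\varphi\oplus\sqrt{1-a}\,\psi$ corresponds to a mixture of states, so $T$ is convex. A constant map gives $T(0)=0$. Inequality (\ref{gibbs}) gives
\begin{equation}\label{Tlow}
T(\alpha)\ge\beta^{-1}\big(\alpha-\log\tr e^{-\beta N}\big),
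\end{equation}
which is positive for $\alpha>0$ and large $\beta$. Finiteness follows from Step 3 below. Thus $T$ is continuous on $(0,\infty)$. The following constructions are used again later.

\step{Step 1: trigonometric feature maps.} A feature map of finite energy can be approximated in $L_2(\mu)$, with an arbitrarily small increase of energy, by one with finitely many nonzero components, all trigonometric polynomials.

To see this, extend $\varphi$ by constants outside a large interval and make it periodic by reflection at distant points. Mollify, project on finitely many coordinates, and normalize. The result is smooth and periodic, so its Fourier sum of degree $r$ is within $O(r^{-4})$ of it in $C^1$. Multiply this sum by $1-O(r^{-4})$ to obtain $\tilde\varphi$ with $0\le1-|\tilde\varphi|^2\le Cr^{-4}$. By the Fej\'er--Riesz theorem, $1-|\tilde\varphi|^2=|P|^2$ for a trigonometric polynomial $P$ of degree at most $2r$. Bernstein's inequality gives $|P'|\le C/r$. Append the real and imaginary parts of $P$ to $\tilde\varphi$.

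Convergence in $L_2(\mu)$ implies convergence of the eigenvalues. By Fatou's lemma, the loss of entropy can also be made arbitrarily small.

\step{Step 2: small $\alpha$.} Take $\beta\ell_1=\log(1/\alpha)+\log\log(1/\alpha)$ in (\ref{Tlow}). Since $\log\tr e^{-\beta N}\le Ce^{-\beta\ell_1}=o(\alpha)$, the lower bound follows.

Conversely, choose a trigonometric polynomial $u$ with mean zero, variance one and $\int u'^2d\mu\le\ell_1+\delta$. Write $c_0-u^4/4=|P|^2$ for a large constant $c_0$, and put
\begin{equation}\label{small}
\varphi=(1+c_0\gamma^4)^{-1/2}\big(1-\gamma^2u^2/2,\ \gamma u,\ \gamma^2\operatorname{Re}P,\ \gamma^2\operatorname{Im}P\big).
\end{equation}
Then $|\varphi|=1$. As $\gamma\to0$, we have $\En(\varphi)\sim\gamma^2\int u'^2d\mu$ and $1-\lambda_0\sim\gamma^2$. Hence $\Ent(\varphi)\ge(1-o(1))\gamma^2\log\gamma^{-2}$. Take $\gamma^2=(1+\delta)\alpha/\log(1/\alpha)$.

\step{Step 3: large $\alpha$, upper bound.} Let $\omega$ be a smooth, even, compactly supported density with variance one and differential entropy at least $\frac12\log(2\pi e)-\delta$. Consider the feature map
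\begin{equation}\label{large}
\varphi(x)=\big(\xi\mapsto(\cos\sqrt t\,x\xi,\ \sin\sqrt t\,x\xi)\big)\in L_2(\omega;\R^2),
\end{equation}
which has energy $t$. Write $\sum_i\lambda_i^k$ as a cyclic integral of the kernel and rescale the differences of the variables by $\sqrt t$. Dominated convergence gives
\[
t^{(k-1)/2}\sum_i\lambda_i^k\longrightarrow(2\pi)^{k-1}\int p^k\int\omega^k\qquad(t\to\infty).
\]
Let $I$ be a random index with $\Pp(I=i)=\lambda_i$. The variable $\sqrt t\,\lambda_I$ is bounded by $2\pi\sup p\sup\omega$, so convergence of its moments gives
\begin{equation}\label{szego}
\sqrt t\,\lambda_I\ \Longrightarrow\ 2\pi\,p(X)\,\omega(\xi),\qquad X\sim\mu,\ \xi\sim\omega\ \text{independent}.
\end{equation}
Take $t=2\pi e^{2\alpha-2h-1+4\delta}$. By Fatou's lemma, $\Ent(\varphi)=-\E\log\lambda_I\ge\alpha+\delta-o(1)$.

\step{Step 4: large $\alpha$, lower bound.} Partition the support into intervals $U$ such that $p_U:=\sup_Up\le(1+\delta)\inf_Up$ and $\sum_Up_U<\infty$. Under (G), lengths of order $\delta/(1+|x|)$ will do. Let $N^\flat$ be the direct sum of the operators with forms $\int_Uu'^2d\mu$. On $U$, its $i$th eigenvalue is at least $\pi^2i^2/\{(1+\delta)|U|^2\}$. Let $V=-\log p_U-h_\delta$ on $U$, where $h_\delta\le h$ is chosen so that $\int Vd\mu=0$. Define
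\begin{equation}\label{aJ}
a_J(x)=\min\{x,\ J+2\log(1+x)\},
\end{equation}
and put $A=a_J(\beta N^\flat)$, which commutes with $V$. As $J\to\infty$, $\int_0^\infty e^{-a_J(x^2)}dx\to\sqrt\pi/2$. Comparing sums with integrals, we get, for a fixed large $J$ and all small $\beta$,
\begin{equation}\label{weyl}
\tr e^{-(A+V)}\le e^h\sum_Up_U\Big(1+\frac{(1+\delta)|U|}{\sqrt{4\pi\beta}}\Big)\le\frac{e^{h+3\delta}}{\sqrt{4\pi\beta}} .
\end{equation}
Now (\ref{gibbs}) gives $\Ent(\varphi)\le\beta\En(\varphi)+h+3\delta-\frac12\log(4\pi\beta)$ for every feature map. Take $1/\beta=4\pi e^{2\alpha-2h-1}$ and let $\delta\to0$. \qed

\subsection*{Proof of Theorem \ref{main}}

The upper bound follows from Theorem \ref{adapt}, so we prove the lower bound over $\mathcal C^\nu(L)$. The first lemma turns bounds at a typical point into bounds at every point, without loss in the constant.

\begin{lemma}\label{trunc}
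Let $R\to\infty$, let $g$ be random real entire functions on $\R^d$, and let $X\sim\mu^{\otimes d}$ be independent of $g$. Assume that:
\begin{itemize}
\item[(a)] $\E|\nabla^rg(X)|^2\le(C_0R)^{2r}$ for all $r\ge0$;
\item[(b)] $|\nabla^jg(X)|/R^j\to1$ in probability for each $j\ge1$;
\item[(c)] for each $j,s\ge1$, the operator norm of $\nabla^{j+s}g(X)$, as a $d^j\times d^s$ matrix, is $o_P(R^{j+s})$.
\end{itemize}
Then there are smooth functions $f$, determined by $g$, such that $|f|\le|g|$, $\Pp\{f(X)\ne g(X)\}\to0$, and $\sup_x|\nabla^jf(x)|\le(1+o(1))R^\nu$ for $0\le j\le\nu$, with a deterministic $o(1)$.
\end{lemma}

\begin{proof}
Put $F_j=R^{-2j}|\nabla^jg|^2-1$, $\Lambda=8C_0R$ and
\[
w=\sum_{j=1}^\nu\sum_{r\ge0}\Lambda^{-2r}|\nabla^rF_j|^2 .
\]
For $r\ge1$, the Leibniz rule gives
\begin{equation}\label{leib}
|\nabla^rF_j|\le R^{-2j}\sum_{s=0}^r\binom rs|\nabla^{j+s}g|\,|\nabla^{j+r-s}g| .
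\end{equation}
By (a), almost surely $|\nabla^rg(X)|=O((2C_0R)^r)$ as $r\to\infty$. Taylor's formula extends this locally uniformly to $\R^d$. So the series for $w$ converges locally uniformly, together with its derivatives.

We claim that $w(X)\to0$ in probability. By (a) and (\ref{leib}), $\Lambda^{-r}\E|\nabla^rF_j(X)|\le C4^{-r}$, so it suffices to treat each fixed $r$. The case $r=0$ is (b). For $r\ge1$, each Leibniz term is a product of two matrices, and at least one of them is covered by (c). Bound that one in operator norm and the other by (a). This proves the claim. Choose $\eta\to0$ such that $\Pp\{w(X)>\eta\}\to0$.

The Leibniz rule and the Cauchy--Schwarz inequality give $|\nabla^kw|\le(2\Lambda)^kw$ everywhere. Hence $|\nabla^k\log(\eta+w)|\le CR^k$ for $1\le k\le\nu$. Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,1/4]$ and $1$ on $[1/2,\infty)$, and put
\[
\zeta=\chi\big(\log(\eta+w)/\log\eta\big).
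\]
Then $\zeta=1$ where $w\le\eta$, and $|\nabla^k\zeta|\le CR^k/\log(1/\eta)$. On the support of $\zeta$ we have $w\le\eta^{1/4}$, and so $|\nabla^jg|\le(1+o(1))R^j$ for $1\le j\le\nu$.

Fix a smooth odd $\psi$ with $\psi(x)=x$ on $[-1,1]$, $0\le\psi'\le1$, and $\psi'=0$ outside $[-2,2]$. Put $B=\min\{R,\log(1/\eta)\}^{1/2}\to\infty$ and $f=\zeta\,B\psi(g/B)$. On the support of $\zeta$, the chain rule gives
\[
|\nabla^j\{B\psi(g/B)\}|\le|\nabla^jg|+CR^j/B .
\]
The terms of $\nabla^jf$ in which $\zeta$ is differentiated are $O(BR^j/\log(1/\eta))$. Thus $|\nabla^jf|\le(1+o(1))R^j$ for $1\le j\le\nu$, and $|f|\le2\sqrt R$. Finally, $f=g$ where $w\le\eta$ and $|g|\le B$.
\end{proof}

\step{Step 1: choice of the feature map.} By passing to subsequences we may assume that $\alpha_n\to\alpha\in[0,\infty]$. Fix a small $\delta>0$, and choose $\varphi$ and two scales $\gamma,b$ as follows.
\begin{itemize}
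\item If $0<\alpha<\infty$, take a fixed trigonometric feature map with $\Ent(\varphi)>\alpha$ and $\En(\varphi)\le(1+\delta)T(\alpha)$. Put $\gamma=b=1$.
\item If $\alpha=0$, take (\ref{small}) with $\gamma^2=(1+\delta)\alpha_n/\log(1/\alpha_n)$. Put $b=1$.
\item If $\alpha=\infty$, take (\ref{large}) with $t=2\pi e^{2\alpha_n-2h-1+4\delta}$. Put $\gamma=1$ and $b=\sqrt t$.
\end{itemize}
In every case $\gamma^2d\to\infty$, and eventually
\begin{equation}\label{feat}
|\varphi^{(r)}|\le\gamma(Cb)^r\quad(r\ge1),\qquad c\gamma^2b^2\le\En(\varphi)\le(1+O(\delta))\,T(\alpha_n).
\end{equation}
Let $I_1,\dots,I_d$ be independent indices with law $(\lambda_i)$, and put $\lambda_{\mathbf I}=\prod_j\lambda_{I_j}$. Then
\begin{equation}\label{spec}
n\lambda_{\mathbf I}\to0\quad\text{in probability}.
\end{equation}
In the first case this is the law of large numbers. In the second, $(1+o_P(1))\gamma^2d$ indices are nonzero, and each contributes a factor at most $2\gamma^2$. In the third, apply the law of large numbers to $\min\{-\log(\sqrt t\lambda_{I_j}),M\}$ for a large $M$, using (\ref{szego}).

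\step{Step 2: the prior.} Let $g_0$ be the centered Gaussian field with covariance $\prod_j\langle\varphi(x_j),\varphi(y_j)\rangle$. By (\ref{feat}) it has an entire version. Put $R^2=d\,\En(\varphi)$ and $v_j=|\varphi'(x_j)|^2$, evaluated at $x=X$. Then $\max_jv_j\le CR^2/d$, and $\sum_jv_j/R^2\to1$ in probability.

The entries of $\nabla^rg_0(X)$ with a repeated index have total variance at most $C_rb^{2r}(\gamma^2d)^{r-1}=o(R^{2r})$. They can be ignored in (b) and (c). Since $\langle\varphi,\varphi'\rangle=0$, the mixed derivatives $\partial_Ug_0(X)$, $U\subset\{1,\dots,d\}$, are independent given $X$, with variances $v_U=\prod_{j\in U}v_j$. Therefore $r!\sum_{|U|=r}(\partial_Ug_0)^2$ has conditional mean $(1+o_P(1))R^{2r}$ and conditional variance $O(R^{4r}/d)$. This proves (b).

For (c), let $M$ be the matrix in question with the repeated-index entries set to zero. Expand
\[
\tr(MM')^2=\sum M_{\mathbf a\mathbf b}M_{\mathbf a'\mathbf b}M_{\mathbf a'\mathbf b'}M_{\mathbf a\mathbf b'} .
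\]
Each term has conditional mean at most $3v_{\mathbf a}v_{\mathbf a'}v_{\mathbf b}v_{\mathbf b'}$, and the mean is zero if all $2(j+s)$ indices are distinct. The expectation is thus $O(R^{4(j+s)}/d)$, which proves (c).

If $\gamma=1$, then (a) follows from (\ref{feat}), and we put $g=g_0$. If $\gamma\to0$, we remove the interactions of high order. The components of $\varphi$ lie in a fixed finite-dimensional space $\mathcal T$ that contains the constants and is closed under differentiation. On $\mathcal T$ we have $\int u'^2d\mu\le C\operatorname{var}_\mu(u)$. Let $\mathcal T_l\subset\mathcal T^{\otimes d}$ consist of the functions whose Hoeffding decomposition has no term of order above $l$. It is closed under differentiation, and $\|\nabla u\|^2\le Cl\|u\|^2$ on it. Hence
\[
\|\nabla^ru\|^2\le(Cl)^r\|u\|^2,\qquad u\in\mathcal T_l .
\]
The expected squared norms of the terms of order $l=0,\dots,d$ of $g_0$ form a binomial law with parameters $d$ and $1-|\int\varphi\,d\mu|^2\le C\gamma^2$. Let $D$ be a large multiple of $\gamma^2d$, so that this law has mass at most $e^{-x}$ above any $x\ge D$. Let $g$ be the projection of $g_0$ on $\mathcal T_D$. Then $g$ satisfies (a). Summing over dyadic blocks of orders gives, for each fixed $r$,
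\[
\big(\E\|\nabla^r(g_0-g)\|^2\big)^{1/2}\le\sum_{i\ge0}(C2^{i+1}D)^{r/2}e^{-2^{i-1}D}\to0 .
\]
So $g$ inherits (b) and (c).

Apply Lemma \ref{trunc}. Since $g_0(X)$ is standard Gaussian, $g(X)^2$ is uniformly integrable, and so $\E\|f-g_0\|^2\to0$. For a deterministic $a=(1-o(1))LR^{-\nu}$, the random function $m=af$ belongs to $\mathcal C^\nu(L)$ almost surely.

\step{Step 3: the Bayes risk.} Write $g_0=\sum_{\mathbf i}\lambda_{\mathbf i}^{1/2}Z_{\mathbf i}u_{\mathbf i}$, with $u_{\mathbf i}$ orthonormal and $Z_{\mathbf i}$ independent standard Gaussian. Let $\hat Z_{\mathbf i}$ be the posterior means. The mutual information between $Z$ and the data is at most $n\E\|m\|^2/(2\sigma^2)\le nL^2/(2\sigma^2)$. The relative entropy of a law with respect to the standard Gaussian is at least half the squared norm of its mean. Hence $\sum_{\mathbf i}\E\hat Z_{\mathbf i}^2\le nL^2/\sigma^2$, and each term is at most one. For every estimator $\hat g$ and every $\eta>0$,
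\[
\E\|\hat g-g_0\|^2\ge1-\sum_{\mathbf i}\lambda_{\mathbf i}\E\hat Z_{\mathbf i}^2\ge1-\eta L^2/\sigma^2-\Pp(n\lambda_{\mathbf I}>\eta).
\]
By (\ref{spec}) and the triangle inequality, every estimator of $m$ has Bayes risk at least
\[
(1-o(1))a^2=(1-o(1))L^2\{d\En(\varphi)\}^{-\nu}.
\]
Use (\ref{feat}) and let $\delta\to0$. \qed

\subsection*{Proof of Theorem \ref{adapt}}

We need three lemmas. The first is an approximation bound that requires no boundary conditions on $m$.

\begin{lemma}\label{jackson}
Let $A=a(N)$ or $A=a(N^\flat)$, where $0\le a(\ell)\le\min\{\beta\ell,\ C\log(2+\ell)\}$. If $\tau\to\infty$ and $\beta\tau/\log\tau\to\infty$, then
\[
\sup_{m\in\mathcal W^\nu(1)}\|\one\{\bA>\beta\tau\}m\|^2\le(1+o(1))\tau^{-\nu}.
\]
\end{lemma}

\begin{proof}
Expand $m$ in products of eigenfunctions $e_i$ of $N$ or $N^\flat$, with eigenvalues $\ell_i$ and coefficients $m_{\mathbf i}$. The functions $e_i'/\sqrt{\ell_i}$ with $\ell_i>0$ are orthonormal. Bessel's inequality, applied to the derivatives in distinct variables, gives
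\[
\sum_{\mathbf i}m_{\mathbf i}^2\sum_{j_1,\dots,j_r\ \text{distinct}}\ell_{i_{j_1}}\cdots\ell_{i_{j_r}}\le\|\nabla^rm\|^2\le1,\qquad r=1,\nu .
\]
By the case $r=1$, the indices with $\max_j\ell_{i_j}>\tau^{\nu+1}$ contribute at most $\tau^{-\nu-1}$. For the other indices, every $a(\ell_{i_j})$ is at most $C\log\tau$. If also $\sum_ja(\ell_{i_j})>\beta\tau$, the inner sum with $r=\nu$ is at least $\beta^{-\nu}(\beta\tau-C\log\tau)^\nu$.
\end{proof}

The second lemma is a duality statement of the kind used in density functional theory \cite{Lieb,MP}.

\begin{lemma}\label{dual}
Assume (C). For $\beta>0$, let $\Psi=\sup_\varphi\{\Ent(\varphi)-\beta\En(\varphi)\}$, the supremum being over feature maps of finite energy. For every $\delta>0$ there is a polynomial $V$ with $\int Vd\mu=0$ and $\log\tr e^{-(\beta N+V)}\le\Psi+\delta$.
\end{lemma}

\begin{proof}
Let $P_1,P_2,\dots$ be the nonconstant orthonormal polynomials of $\mu$. For $y\in\R^r$, let $F_r(y)$ be the supremum of $\Ent(\rho)-\beta\En(\rho)$ over states of finite energy with $\int P_kq_\rho\,d\mu=y_k$ for $k\le r$. This function is concave, and it is bounded above by (\ref{gibbs}). It is finite near zero, as the rank one state with density $1+\sum y_kP_k$ shows. It therefore has a supergradient $(v_k)$ at zero. With $V=\sum v_kP_k$, every state of finite energy satisfies
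\[
\Ent(\rho)-\tr\rho(\beta N+V)\le F_r(0).
\]
The equality case of (\ref{gibbs}) gives $\log\tr e^{-(\beta N+V)}\le F_r(0)$. It remains to show that $\lim_rF_r(0)\le\Psi$.

Choose states $\rho_r$ within $1/r$ of the supremum $F_r(0)\ge0$. By (\ref{gibbs}) with $H=\beta N/2$, their energies are bounded. Their decreasing eigenvalues satisfy $\sum_i\lambda_{r,i}\ell_i\le\En(\rho_r)$ by Ky Fan's principle, so $\lambda_{r,i}\le Ci^{-3}$ for $i\ge1$. Along a subsequence, each $\lambda_{r,i}^{1/2}u_{r,i}$ converges uniformly, and weakly in $\mathbb H^1$, to some $\varphi_i$. The $\varphi_i$ are orthogonal in $L_2(\mu)$.

By dominated convergence, the entropies converge and $q_{\rho_r}\to\sum_i\varphi_i^2$ in $L_1$. This limit has integral one and is orthogonal to every $P_k$, so it equals one. Thus $\varphi=(\varphi_i)$ is a feature map, with $\En(\varphi)\le\liminf\En(\rho_r)$ and $\Ent(\varphi)=\lim\Ent(\rho_r)$.
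\end{proof}

The third lemma says that a centered potential is almost invisible to a bounded function, although it does not commute with $A$.

\begin{lemma}\label{typical}
Let $A$ and $H$ be self-adjoint and bounded below. Let $V$ be a function bounded below, with $\int Vd\mu=0$ and $\int e^{sV}d\mu<\infty$ for some $s>0$. Suppose that, for all small $\theta>0$ and all small real $y$,
\begin{equation}\label{star}
e^{-(\theta+iy)V}e^{-\theta A}=e^{-\theta H}Z_{\theta,y},\qquad\|Z_{\theta,y}\|\le e^{C\theta(\theta+|y|)} .
\end{equation}
Then for all $w$ and $\delta>0$ there are $C,c>0$ such that every bounded $f$ satisfies
\[
\|\one\{\bH>(w+2\delta)d\}f\|\le\|\one\{\bA>wd\}f\|+Ce^{-cd}\sup|f| .
\]
\end{lemma}

\begin{proof}
Let $\Pi=\one\{\bH>(w+2\delta)d\}$ and $u=\one\{\bA\le wd\}f$. With $\xi$ standard Gaussian, put $\chi(v)=\Pp(v+\sqrt d\,\xi\le\delta d)$ and write
\[
f=\chi(\bV)u+\chi(\bV)(f-u)+\{1-\chi(\bV)\}f .
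\]
The second term has norm at most $\|f-u\|$. By Chernoff's bound for $\bV(X)+\sqrt d\,\xi$, the third has norm at most $e^{-cd}\sup|f|$. For the first term, Laplace inversion gives
\[
\chi(\bV)u=\frac1{2\pi}\int_\R z^{-1}e^{z\delta d+dz^2/2}\,e^{-z\bV}u\,dy,\qquad z=\theta+iy .
\]
On $|y|\le y_1$, the tensor power of (\ref{star}) yields
\[
\|\Pi e^{-z\bV}u\|=\|\Pi e^{-\theta\bH}Z_{\theta,y}^{\otimes d}e^{\theta\bA}u\|\le e^{-2\theta\delta d+C\theta(\theta+y_1)d}\|f\| .
\]
For small $y_1$ and $\theta$, this part of the integral contributes $O(e^{-\theta\delta d/2})\|f\|$. On $|y|>y_1$ the integrand has norm at most $\theta^{-1}e^{C\theta d-dy^2/2}\|f\|$. Its integral is exponentially small once $\theta$ is small compared with $y_1^2$.
\end{proof}

We now prove the theorem. For a pilot $K_1$, put
\[
B_\nu(K_1)=\{dT(\alpha_n)\}^\nu\sup_{m\in\mathcal W^\nu(1)}\inf_u\big\{\|m-u\|^2+\|u\|_K^2/k_n\big\}.
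\]
By Proposition \ref{propT}, $dT(\alpha_n)\le Ce^{2\alpha_n}\log n$, and (\ref{range}) gives $\alpha_n=o(\sqrt{\log n})$. So the remainder in Proposition \ref{gcv} is negligible, and it suffices to obtain $\limsup B_\nu\le1$ for all $\nu$. The reverse inequality in (\ref{attain}) is the lower bound of Theorem \ref{main}.

For each $(n,d)$, choose a pilot that minimizes $\sum_\nu2^{-\nu}\min\{1,(B_\nu-1)_+\}$ up to $1/n$. We must show that the infimum tends to zero. We may again assume that $\alpha_n\to\alpha\in[0,\infty]$. It is then enough to find, for each $\eta>0$, pilots with $\limsup B_\nu\le(1+\eta)^\nu$ for all $\nu$.

\step{Case $\alpha=0$.} Let $s=\alpha_n/\log(1/\alpha_n)$ and $k=sd$. Then $k\to\infty$, $k\log(1/s)\sim\log n$ and $dT(\alpha_n)\sim\ell_1k$.

Under (C), take the first kernel in (\ref{skernels}). Let $u_i$ be the coefficients of a univariate function $u$ in the eigenbasis of $N$. Since $\{u(0)-u_0\}^2\le C\int u'^2d\mu$,
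\[
\|u\|_{K_1}^2=\frac{u(0)^2}{1-s}+\frac1s\int_0^1u'^2dx\le(1+4s)\Big(u_0^2+\sum_{i\ge1}\frac{C\ell_i}{s}u_i^2\Big).
\]
Put $a(0)=0$ and $a(\ell)=1+\log(\ell/\ell_1)\le\ell/\ell_1$ for $\ell\ge\ell_1$. For small $s$, we have $C\ell_i/s\le(C\ell_1/s)^{a(\ell_i)}$. With $A=a(N)$ and $u=\one\{\bA\le(1-\delta)k\}m$, taking tensor products gives
\[
\|u\|_K^2\le e^{4k}(C\ell_1/s)^{(1-\delta)k}=n^{1-\delta+o(1)} .
\]
Lemma \ref{jackson} gives $\|m-u\|^2\le(1+o(1))\{(1-\delta)\ell_1k\}^{-\nu}$.

Under (G), take the second kernel in (\ref{skernels}) and $u=\one\{\bN\le(1-\delta)k\}m$. Then $\|u\|_K^2\le(1-s)^{-d}s^{-(1-\delta)k}=n^{1-\delta+o(1)}$. The Hermite identity $\|\nabla^\nu m\|^2=\langle m,\bN(\bN-1)\cdots(\bN-\nu+1)m\rangle$ gives the required bound
\begin{equation}\label{hermite}
\|\one\{\bN>\tau\}m\|^2\le(\tau-\nu)^{-\nu},\qquad\tau>\nu .
\end{equation}

\step{Case $\alpha=\infty$.} Put $t=2\pi e^{2\alpha_n-2h-1-10\delta}$ and $\beta=1/(2t)$. Take the commuting operators $A,V$ of (\ref{weyl}), and let $K_1$ be the kernel of $e^{-(A+V)}$ divided by its trace. Put
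\[
u=\one\{\bV\le\delta d\}\one\{\bA\le d/2\}m .
\]
By (\ref{weyl}), $\|u\|_K^2\le e^{d/2+\delta d}(\tr e^{-(A+V)})^d\le ne^{-\delta d}$. Both $\log(dt)$ and $\sqrt{\log n}$ are $o(d)$. Hence $\|u\|_K^2/k_n=o((dt)^{-\nu})$. Lemma \ref{jackson} and Chernoff's bound give $\|m-u\|^2\le(1+o(1))(dt)^{-\nu}$.

\step{Case $0<\alpha<\infty$.} Under (G) the required bound is obtained in the proof of Theorem \ref{gauss}, so assume (C). Let $1/\beta>0$ be a subgradient of $T$ at $\alpha$. Then $\Psi\le\alpha-\beta T(\alpha)$. Fix $0<t<T(\alpha)$ and $0<6\delta<\beta\{T(\alpha)-t\}$, and take $V$ from Lemma \ref{dual}.

Let $A=a_J(\beta N)$, $P=\one\{\beta N\le J\}$ and $Q=I-P$. With $v=\sup_{[0,1]}|V|$, define
\[
H=A+PVP-\delta P-(v+v^2/\delta)Q .
\]
By the Cauchy--Schwarz inequality, the bounded operator $A+V-H$ is nonnegative. The operator $H$ commutes with $P$, and the min-max principle gives
\[
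\tr e^{-H}\le e^\delta\tr e^{-(\beta N+V)}+e^{v+v^2/\delta}\tr Qe^{-A}.
\]
The last trace tends to zero as $J\to\infty$. Fix $J$ so that $\tr e^{-H}\le e^{\Psi+3\delta}$.

We check (\ref{star}). By (\ref{aJ}), the domain of $e^{A/4}$ is $\mathbb H^1$, on which multiplication by $V$ is bounded. By symmetry and the three lines theorem, $W(z)=e^{zA}Ve^{-zA}$ is bounded and analytic for $|\operatorname{Re}z|<1/4$. In particular $W(\theta)=V+O(\theta)$, and so $\|e^{-iyW(\theta)}\|\le e^{C\theta|y|}$. Next, $M(\theta)=e^{\theta H}e^{-\theta A}$ is a scalar on the range of $Q$ and a finite matrix on the range of $P$. Thus $M(\theta)=I+\theta(H-A)+O(\theta^2)$. Now
\[
e^{-(\theta+iy)V}e^{-\theta A}=e^{-\theta H}\,M(\theta)e^{-\theta W(\theta)}\,e^{-iyW(\theta)},
\]
and $M(\theta)e^{-\theta W(\theta)}=I-\theta(A+V-H)+O(\theta^2)$ has norm at most $1+C\theta^2$. This proves (\ref{star}).

Let $K_1$ be the kernel of $e^{-H}/\tr e^{-H}$, and put $u=\one\{\bH\le(\beta t+2\delta)d\}m$. Lemmas \ref{jackson} and \ref{typical} and the trace bound give
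\begin{equation}\label{approx}
\|m-u\|^2\le(1+o(1))(dt)^{-\nu},\qquad\|u\|_K^2\le e^{(\beta t+\Psi+5\delta)d}\le e^{(\alpha-\delta)d}.
\end{equation}
Since $k_n=e^{(\alpha+o(1))d}$, we obtain $\limsup B_\nu\le\{T(\alpha)/t\}^\nu$. \qed

\subsection*{Proof of Theorem \ref{universal}}

There are $O(\log n)$ candidates, all bounded by $\log n$. Given the first half of the sample, the validation error of a candidate, minus the average of the $\varepsilon_i^2$, is an unbiased estimate of its loss with variance $O(n^{-1}\log^4n)$. Selection therefore adds $O(n^{-1/2}\log^3n)$ to the risk of the best candidate, which is negligible. Halving $n$ changes $T(\alpha_n)$ by a factor $1+o(1)$. So it suffices to find a good pilot in the list when $\alpha_n\to\alpha<\infty$.

For $\alpha=0$, the kernels (\ref{skernels}) were treated above. For $\alpha>0$ under (G), the proof of Theorem \ref{gauss} applies to a Gaussian kernel with rational parameter slightly below $T(\alpha)$.

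For $\alpha>0$ under (C), consider the pilot $K_1$ in (\ref{approx}). Give $\mathbb H^1$ the norm whose reproducing kernel is $1+x\wedge y$. The eigenvalues of $K_1$ are $O((1+\ell_i)^{-2})$, and all but finitely many of its eigenfunctions are those of $N$. Hence $K_1(x,y)=\sum_iv_i(x)v_i(y)$ with $\sum_i\|v_i\|_{\mathbb H^1}^2<\infty$, and $\Gamma=\sum_iv_i\otimes v_i$ is compact on $\mathbb H^1$. Given a small rational $\eta$, choose polynomials with rational coefficients such that $\|\sum_iP_i\otimes P_i-(1-4\eta)\Gamma\|\le\eta$. The listed kernel
\[
K_1^*(x,y)=\eta(1+x\wedge y)+\sum_iP_i(x)P_i(y)
\]
lies between $(1-4\eta)K_1$ and $(1-4\eta)K_1+2\eta(1+x\wedge y)$ in the positive semidefinite order. It is therefore a pilot, and $\|u\|_{K^*}^2\le(1-4\eta)^{-d}\|u\|_K^2$. For small $\eta$, (\ref{approx}) holds for $K^*$ with the bound $e^{(\alpha-\delta/2)d}$. \qed

\subsection*{Proof of Proposition \ref{local}}

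We use Korovkin's test functions $L\cos x_j$ and $L\sin x_j$, which belong to $\mathcal C^\nu(L)$. Their conditional biases are the real and imaginary parts of $Lb_j(x)$, where $b_j(x)=\sum_lw_l(x)e^{iX_{lj}}-e^{ix_j}$. Taking the real part of $e^{-ix_j}b_j(x)$ gives
\[
\sum_j|b_j(x)|\ge\min_l\sum_j\{1-\cos(X_{lj}-x_j)\}.
\]
Let $x$ be drawn from the design, and let $\xi,\xi'$ be independent with law $\mu$. The minimum is at most $d/s$ with probability at most $n\{e\,\E e^{-s(1-\cos(\xi-\xi'))}\}^d$. This tends to zero for a fixed large $s$, because $\mu$ has a density. Hence $\E\|b_j\|^2\ge1/(4s^2)$ for some $j$. \qed

\subsection*{Proof of Theorem \ref{gauss}}

Put $t_0=\kappa(1+\kappa)$, $\omega=1+2\kappa$, $q=\kappa/(1+\kappa)$ and $G=N+t_0x^2$. Multiplication by $\sqrt p$ turns $N+\frac12$ into $-\partial^2+x^2/4$, and $G+\frac12$ into $-\partial^2+\omega^2x^2/4$. So $G$ has the eigenvalues $\kappa+\omega i$, $i\ge0$. By Mehler's formula, $\exp\{-s(-\partial^2+\omega^2x^2/4)\}$ has the kernel
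\[
\Big(\frac{\omega}{4\pi\sinh\omega s}\Big)^{1/2}\exp\Big\{-\omega\,\frac{(x^2+y^2)\cosh\omega s-2xy}{4\sinh\omega s}\Big\}.
\]
Comparing kernels gives two identities. First, $K_1(x,y)=e^{-t_0(x-y)^2/2}$ acts on $L_2(\mu)$ as
\begin{equation}\label{gk}
(1+\kappa)^{-1}q^{(G-\kappa)/\omega}.
\end{equation}
Its entropy is $\alpha$ and its energy is $t_0$, so $T(\alpha)\le t_0$. Second,
\begin{equation}\label{split}
e^{-sG}=e^{(s-b)/2}e^{-ax^2}e^{-bN}e^{-ax^2},\qquad\sinh b=\frac{\sinh\omega s}{\omega},\quad a=\frac{\cosh\omega s-\cosh b}{4\sinh b}.
\end{equation}
Here $b=s+O(s^3)$ and $a=t_0s/2+O(s^3)$.

Fix $0<\eta<1$. We check (\ref{star}) for
\[
A=(1+\eta)^2N,\qquad V=t_0(x^2-1),\qquad H=(1-\eta)G-t_0 .
\]
By the Hermite recurrence, multiplication by $x^{2k}$ is a sum of $4^k$ weighted shifts. Each moves the index $i$ by at most $2k$, with a weight at most $(i+2k)^k$. Hence
\[
\|e^Nx^{2k}e^{-(1+\eta)N}\|\le(4e^2)^k\sup_i(i+2k)^ke^{-\eta i}\le C^kk! .
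\]
Summing the exponential series gives $\|e^Ne^{-iyx^2}e^{-(1+\eta)N}\|\le e^{C|y|}$ for small $y$. Since $e^{-iyx^2}$ is unitary, the three lines theorem yields
\begin{equation}\label{interp}
\|e^{\theta N}e^{-iyx^2}e^{-\theta(1+\eta)N}\|\le e^{C\theta|y|},\qquad0\le\theta\le1 .
\end{equation}
Given a small $\theta$, choose $s$ in (\ref{split}) so that $a=\theta t_0$. Then $b/2\le\theta(1+\eta)$ and $s/2\ge\theta(1-\eta)$. By (\ref{interp}),
\[
e^{-(\theta+iy)V}e^{-\theta A}=e^{\theta t_0}e^{-ax^2}e^{-bN/2}\,Z,\qquad\|Z\|\le e^{C\theta|y|}.
\]
By (\ref{split}) and the polar decomposition, $e^{-ax^2}e^{-bN/2}=e^{(b-s)/4}e^{-sG/2}U$ with $\|U\|\le1$. Finally, $e^{\theta t_0}e^{-sG/2}$ is $e^{-\theta H}$ times a contraction. This proves (\ref{star}).

Let $0<t<t_0$. Apply Lemma \ref{typical} with $w=(1+\eta)^2t$ and with $\eta,\delta$ small, and use (\ref{hermite}). We obtain $\delta'>0$ such that, uniformly over $m\in\mathcal W^\nu(1)$, the function $u=\one\{\mathbf G\le(2t_0-\delta')d\}m$ satisfies
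\[
\|m-u\|^2\le(1+o(1))(dt)^{-\nu}.
\]
Since $(2t_0-\kappa)/\omega=\kappa$, identity (\ref{gk}) gives $\|u\|_K^2\le e^{(\alpha-c)d}$. Apply Proposition \ref{gcv} and let $t\uparrow t_0$. The maximal risk of the Gaussian pilot is at most $(1+o(1))L^2(dt_0)^{-\nu}$. The lower bound of Theorem \ref{main} then forces $T(\alpha)\ge t_0$. Hence $T(\alpha)=t_0$, and $\limsup B_\nu(K_1)\le1$ for every $\nu$. \qed

\end{document}
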